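\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\bd}{{\mathbb D}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\aut}{\operatorname{Aut}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Semialgebraic covers of quasi-projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
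\maketitle

Locally symmetric varieties, Abelian varieties, algebraic tori and the mixed
Shimura varieties assembled from them all have universal covers that can be
described by finitely many real polynomial inequalities. Many of these
varieties are not compact. We study the converse problem:
$$
\mbox{\it Which quasi-projective varieties have a cover of this kind?}
$$
A complex space is called {\it semialgebraic} if it is biholomorphic to an open
semialgebraic subset of a projective variety. When the space is a cover, nothing
is assumed about the deck transformations.

Following the work of Claudon, H\"oring and Koll\'ar \cite{chk} on
quasi-projective covers, Koll\'ar and Pardon treated the case when the base is
projective and the deck group is already known to be a cocompact lattice.

\begin{thm}\cite[Thm.3]{kp}\label{kp.thm}
Suppose that $\Gamma$ acts freely, properly discontinuously and cocompactly on an
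irreducible bounded symmetric domain $\bd$, $\dim\bd\geq2$. A connected
$\Gamma$-cover of a smooth projective variety is semialgebraic iff it is
biholomorphic to $\bd\times F$ with $F$ projective.
\end{thm}

Their conjecture on universal covers was settled in a recent preprint of OpenAI.

\begin{thm}\cite[Thm.1.1]{oai1}\label{oai.thm}
The universal cover of a normal projective variety is semialgebraic iff it is
biholomorphic to $\bd\times\CC^m\times F$, where $\bd$ is a bounded symmetric
domain and $F$ is normal, projective and simply connected.
\end{thm}

Our main result applies to every Galois cover of every normal quasi-projective
variety. Neither compactness nor any property of the group is assumed; the
symmetric domain and the lattice are part of the conclusion. A point counts as
a bounded symmetric domain.

\begin{thm}\label{main.thm}
Let $X$ be a normal quasi-projective variety over $\CC$ and $\pi:U\to X$ a
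connected Galois cover with group $\Gamma$. Assume that $U$ is semialgebraic.
Then there are a bounded symmetric domain $\bd$, a homomorphism
$\rho:\Gamma\to\aut(\bd)$ and a $\rho$-equivariant holomorphic map
$f:U\to\bd$ with the following properties.
\begin{enumerate}
\item $\rho(\Gamma)$ is a lattice, that is, it is discrete and has finite covolume.
\item $f$ is a topological fiber bundle whose fibers are biholomorphic to
irreducible quasi-projective varieties.
\item For every open set $\bd'\Subset\bd$ there are a morphism of
quasi-projective varieties $\cQ\to B$ and an open embedding $\bd'\to B$ such that
$f^{-1}(\bd')\cong\cQ\times_B\bd'$ over $\bd'$.
\end{enumerate}
\end{thm}

In view of Theorems \ref{kp.thm} and \ref{oai.thm}, one expects $f$ to be a
holomorphic product. This is false, even for universal covers. So the conjecture
of Koll\'ar and Pardon does not extend to open varieties in its product form.

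\begin{thm}\label{ex.thm}
There is a smooth quasi-projective 4-fold whose universal cover is semialgebraic
but not biholomorphic to the product of a bounded domain and a quasi-projective
variety. Here $\bd$ is the disc, and the fibers of $f$ fall into uncountably many
biholomorphism classes.
\end{thm}

For semisimple groups we get the following. By Borel density and Mostow rigidity,
it contains Theorem \ref{kp.thm}.

\begin{cor}\label{ss.cor}
In Theorem \ref{main.thm}, assume that $\Gamma$ is a torsion free linear group
whose Zariski closure has semisimple identity component. Then $\rho$ is injective,
so $\Gamma$ is a lattice in $\aut(\bd)$. If, in addition, $X$ is projective, then
$X\to\bd/\Gamma$ is a holomorphic fiber bundle and $U\cong\bd\times F$ with $F$
projective.
\end{cor}

\begin{rem}
The fibers of $f$ are the common level sets of the bounded holomorphic functions
on $U$, so $f$ is unique. There are two extreme cases. A semialgebraic Galois
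cover with only constant bounded holomorphic functions is quasi-projective. One
that receives only constant holomorphic maps from affine curves is a bounded
symmetric domain.
\end{rem}

\begin{say}[Main steps of the proof]
Sections \ref{wedge.sec}--\ref{red.sec} do not involve $\Gamma$. We show that a
pseudoconvex semialgebraic set is, up to a generically finite map, a family of
quasi-projective varieties over a base that looks like a Siegel domain $\Omega$
near some boundary point $p$. The main tool is the involutivity theorem for
microsupports.

In Section \ref{leaf.sec} we spread this family over all of $U$ and obtain
$f:U\to\cV$, where $\cV$ is a taut manifold. Section \ref{disc.sec} shows that
$\Gamma$ acts on $\cV$ through a discrete group.

To prove $\cV\cong\Omega$ we need points that approach $p$ nontangentially and
stay in a compact subset of $\cV/\Gamma$. For compact $X$ any nontangential
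sequence works. In general all of them could run into the cusps, and this is the
main difficulty. In Section \ref{rec.sec} we measure depth in the cusps by an
automorphic form, and show that from any very deep nontangential point one can
move to a less deep one closer to the boundary.
\end{say}

\begin{say}[Earlier work]
For the universal cover of a projective variety, Theorem \ref{main.thm} follows
from \cite{oai1}, and much of the argument outlined there does not seem to need
simple connectivity. Two devices that we use also appear in that paper: a bounded
plurisubharmonic trace shows that the fibers are intrinsic, and an extension
theorem of Kobayashi--Ochiai type leads to discreteness. The companion paper
\cite{oai2} proves that bounded semialgebraic domains with compact quotient are
symmetric, using analytic discs, scaling along a generic edge and Vey's theorem
\cite{vey}. Our Section \ref{wedge.sec} is close to it in spirit. We do not use
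the results of these papers, nor the Abundance or Abelianity Conjectures.
A metric variant of the problem is studied in \cite{rog}.

Localization at a peak point and scaling go back to \cite{ros,sib,fra}, and the
deformation of discs in (\ref{edge.lem}) follows Tumanov \cite{tum}.
Proposition \ref{ab.prop} is an analog of Nadel's semisimplicity theorem
\cite{nad}; its proof uses the pseudoconvexity of flow domains, as in \cite{for}.
The argument of Section \ref{rec.sec} is modeled on the non-divergence arguments
of Kazhdan and Margulis.
\end{say}

\section{Wedges}\label{wedge.sec}

Varieties are irreducible, and ``Zariski'' always refers to the complex Zariski
topology. See \cite{bcr} for semialgebraic sets and Nash (that is, real analytic
and semialgebraic) manifolds. A real submanifold $\Sigma$ of a complex manifold
$N$ is {\it generic} if $T\Sigma+iT\Sigma=TN$ along $\Sigma$. The rank of a
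system of Nash functions equals its transcendence degree. Hence a dense open
subset of a connected Nash submanifold is generic in its Zariski closure.

We write psh for plurisubharmonic, and pseudoconvex means locally Stein. The
{\it continuity principle} says that a continuous family of analytic discs whose
boundaries lie in a Stein open set is contained in it as soon as one member is.

\begin{defn}[Wedges]\label{wedge.defn}
Let $U$ be an open semialgebraic subset of a smooth variety $N$ and
$p\in\partial U$. The {\it branches} of $U$ at $p$ are the connected components of
its intersection with a small ball around $p$. For a branch $W$, let $C_p(W)$ be
the set of those $v\in T_pN$ for which
\begin{enumerate}
\item $x+tv'\in W$ for all $x\in W$ near $p$, all $v'$ near $v$ and all small $t>0$.
\end{enumerate}
This is an open convex cone, independent of the choice of $C^1$ coordinates.
Property (1) then holds for $x\in\bar W$ as well, so $0\notin C_p(W)$.

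Let $\Sigma\subset\partial U$ be a submanifold through $p$. We say that $W$ is a
{\it wedge along $\Sigma$} at $p$ if $C_p(W)\neq\emptyset$ and
\begin{enumerate}\setcounter{enumi}{1}
\item $\overline{C_p(W)}$ contains every limit of vectors $(x_j-\sigma_j)/t_j$,
where $t_j>0$ and both $x_j\in W$ and $\sigma_j\in\Sigma$ tend to $p$.
\end{enumerate}
In this case $C_p(W)+T_p\Sigma=C_p(W)$. For $\Sigma=\{p\}$ we simply say
{\it wedge}; then $\overline{C_p(W)}$ is the tangent cone of $W$.
\end{defn}

\begin{lem}\label{edge.lem}
Let $U\subset N$ be semialgebraic and pseudoconvex, and $\Sigma\subset\partial U$
a generic Nash submanifold. At almost every $p\in\Sigma$, every branch of $U$ is
a wedge along $\Sigma$. Consequently, outside a proper algebraic subset of $N$,
all branches of $U$ are wedges.
\end{lem}

\begin{proof}
The set of points where some branch is not a wedge is semialgebraic. If it were
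Zariski dense, it would contain a generic Nash submanifold. So it is enough to
prove the first claim.

Write $\Sigma=\{y=g(x,w)\}$ in holomorphic coordinates $z=x+iy\in\CC^d$ and $w$.
The substitution $z\mapsto z+ig(z,w)$ is real analytic, and holomorphic on each
slice $w=\mathrm{const}$. All our discs lie in such slices, so we may assume that
$\Sigma=\{y=0\}$, with coordinate $\sigma=(x,w)$.

{\it Step 1.} Let $\beta$ be a composite of real analytic blow-ups with smooth
centers, starting with $\Sigma$, after which $|y|^2$ and the functions whose signs
define $U$ have simultaneous normal crossings. It is proper and surjective with
connected fibers. Take $p=(\sigma_0,0)$, where $\sigma_0$ is a regular value of
$\sigma\circ\beta$ on every stratum. By Ehresmann's argument, a neighborhood of
$E:=\beta^{-1}(p)$ is diffeomorphic to a product $\Sigma'\times T$, compatibly
with the strata, where $\Sigma'$ is a neighborhood of $\sigma_0$ and
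$$
\beta(\sigma,\tau)=\bigl(\sigma,h(\sigma,\tau)\bigr).
$$
Cut $T$ open along $E$, keeping the notation. Then $T$ is a manifold with corners
whose boundary is $E$. The map $h$ vanishes exactly on $\Sigma'\times E$, and
locally it is a monomial times a nowhere zero vector. Thus $h/|h|$ extends
continuously. Let $e(\ell)$ be its value at $(\sigma_0,\ell)$ for $\ell\in E$.

Let $\Phi_t$ be the flow of an inward pointing vector field on $T$ that is tangent
to the remaining divisors. For small $t>0$, whether $\beta(\sigma,\Phi_t\ell)$ lies
in $U$ depends only on the stratum of $\ell\in E$. The points $\ell$ for which it
does form an open subset of $E$. Since $\beta$-preimages of connected sets are
connected, a branch $W$ corresponds to one connected component $L$ of this subset.

The normal direction of a limit as in (\ref{wedge.defn}.2) lies in $e(\bar L)$.
So we fix $\ell_*\in L$ and have to find $\nu$, with direction arbitrarily close
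to $e(\ell_*)$, such that $T_p\Sigma+i\nu\subset C_p(W)$.

{\it Step 2.} Let $G:\Sigma'\times S^1\to\RR^d$ be $C^\infty$-small and
$(x_0,w)\in\Sigma'$. There is a unique small analytic disc
$z(\lambda)=x(\lambda)+iy(\lambda)$ with
$$
y(\theta)=G\bigl(x(\theta),w,\theta\bigr)\ \mbox{ for }|\theta|=1,
\qquad x(1)=x_0 .
$$
This is Bishop's equation. It is solved by the implicit function theorem in
$C^{2,1/2}$, and the solution depends differentiably on the data.

Fix nonzero smooth functions $\chi,\psi\geq0$ on $S^1$ such that $\chi$ vanishes
near $1$ and $\chi>0$ on the support of $\psi$. For small $\delta\geq0$ and
$a\in\RR^d$ take
$$
G=h\bigl(\sigma,\Phi_{\delta\chi(\theta)}\ell_*\bigr)+\psi(\theta)a,
\qquad (x_0,w)=\sigma_0 .
$$
Since $y(\theta)$ vanishes near $1$, we have $-z'(1)=i\nu(a)$, where
$$
\nu(a)=\frac1\pi\int_{S^1}|\theta-1|^{-2}\,y(\theta)\,|d\theta| .
$$
For $\delta=0$, $\nu(a)$ is a positive multiple of $a$. Fix a small $\delta>0$.
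Then $\nu$ is a diffeomorphism on a small ball $A$ around $0$, and the direction
of $\nu(0)\neq0$ is as close to $e(\ell_*)$ as we like.

{\it Step 3.} Let $p_j=\beta(\sigma_j,\Phi_{t_j}\ell_j)\in W$ tend to $p$, let
$r_j\downarrow0$ and let $v_j\to v\in T_p\Sigma+i\nu(0)$. It remains to show that
$p_j+r_jv_j\in W$ along a subsequence.

We may assume that the $\ell_j$ converge and lie in one orthant of a chart around
the limit. Join $\ell_j$ linearly to a fixed point of this orthant, then by a
fixed path in $L$ to $\ell_*$, and return the same way, pausing at the corners.
This gives smooth contractible loops $\ell_j(\theta)$ in $L$ that converge in
$C^\infty$, with $\ell_j(1)=\ell_j$ and $\ell_j(\theta)=\ell_*$ on the support of
$\chi$. The functions
$$
G_j=h\bigl(\sigma,\Phi_{t_j+\delta\chi(\theta)}\ell_j(\theta)\bigr)+\psi(\theta)a
$$
converge to $G$. The boundaries of the corresponding discs lie in $W$ if $A$ is
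small, depending only on $\ell_*$ and $\delta$. They stay in $W$ while we shrink
first $a$, then $\delta$ and then the loop, and this ends with a constant disc.
So the discs lie in $W$.

Take the disc with $(x_0,w)=\sigma_j+r_j\xi$, where $\xi\in T_p\Sigma$, and write
its value at $\lambda=1-r_j$ as $p_j+r_j\Psi_j(\xi,a)$. Since $\partial_\sigma h=0$
on $\Sigma'\times E$, the maps $\Psi_j$ converge locally uniformly to
$\xi+i\nu(a)$. By degree theory, $v_j$ is in the image of $\Psi_j$ for large $j$.
\end{proof}

\begin{lem}\label{wedge.props}
Let $U\subset N$ be pseudoconvex and semialgebraic, and assume that all of its
branches are wedges. Let $W$ be a branch at $p$. The following hold near $p$.
\begin{enumerate}
\item $W$ is the region above a Lipschitz graph. In particular, it is a single
branch at each of its boundary points.
\item If a holomorphic map $g$ from a connected manifold to $\bar W$ takes some
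value in $W$, then its image lies in $W$.
\item The set
$$
\Lambda_W:=\{(x,\xi)\in T^*N: x\in\bar W,\ \Re\xi\geq0\mbox{ on the tangent cone
of $W$ at $x$}\}
$$
is closed and has pure real dimension $2\dim N$. If a local holomorphic function
on $T^*N$ vanishes on $\Lambda_W$, then its complex Hamiltonian flow preserves
$\Lambda_W$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from (\ref{wedge.defn}.1). For (2), fix $v\in C_p(W)$ and let
$\delta$ be the distance to $\partial W$. The psh functions $-\log\delta(g+tv)$ are
at most $\log(1/t)+O(1)$, and they stay bounded on some open set as $t\to0$. By
the two constants theorem, at any given point they are at most $c\log(1/t)+O(1)$
for some $c<1$. Thus $\delta(g+tv)>t|v|$ there for small $t$, which proves (2).

For (3) we check that $\Lambda_W$ is the microsupport of the sheaf $\ZZ_{\bar W}$.
By \cite[5.3.8]{ks}, the microsupport at $x$ lies in the dual cone of $C_x(W)$.
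Conversely, if $(x,\xi)\in\Lambda_W$, there is a $C^1$ function that is
nonnegative on $\bar W$, vanishes at $x$ and has differential $\Re\xi$ there. So
$(x,\xi)$ is in the microsupport by definition. Microsupports are closed and
involutive, hence invariant under the Hamiltonian flow of any real $C^2$ function
that vanishes on them \cite[6.5.2, 6.5.4]{ks}. Apply this to real and imaginary
parts. Involutivity also gives the lower bound for the dimension. The upper bound
holds since $\Lambda_W$ lies in the conormal bundles of a stratification.
\end{proof}

\begin{say}[Scaling and Siegel points]\label{scale.say}
Let $W$ be a pseudoconvex wedge at $p$ along a generic Nash submanifold $\Sigma$
of codimension $d$. For $\sigma\in\Sigma$ near $p$ choose holomorphic coordinates
$(z=x+iy,w)$ centered at $\sigma$, depending smoothly on $\sigma$, in which
$$
\Sigma=\{y=H_\sigma(w,w)+|x|^2e+O(3)\}.
$$
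Here $H_\sigma$ is a vector of Hermitian forms, $C_p(W)=\{y\in C_0\}$ for a cone
$C_0\subset\RR^d$, and $e\in C_0$ is fixed. Put $H=H_p$ and
$$
\Omega:=\{(z,w): \Im z-H(w,w)\in C_0\}.
$$
Let $a_{\sigma,t}(z,w)$ be the point whose coordinates centered at $\sigma$ are
$(tz,\sqrt t\,w)$. Let $\sigma_j\to p$, $t_j\downarrow0$ and $a_j=a_{\sigma_j,t_j}$.
By (\ref{wedge.defn}.1--2),
\begin{enumerate}
\item each compact subset of $\Omega$ lies in $a_j^{-1}(W)$ for large $j$, and all
limits of points of $a_j^{-1}(W)$ lie in $\bar\Omega$.
\end{enumerate}
For $c\in C_0$ and $0\leq r\leq1$, the discs
$\lambda\mapsto\bigl(ic+ir^2H(w,w),r\lambda w\bigr)$ have their boundaries in
$\Omega$. By (1) and the continuity principle their centers lie in $\bar\Omega$.
Hence $H(w,w)\in\bar C_0$ for all $w$.

We call $p$ a {\it Siegel point} if $\bar C_0$ contains no line and
$H(w,w)\neq0$ for $w\neq0$. Then $\Omega$ is a Siegel domain of the second kind;
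in particular it is convex. Choose independent linear forms $\xi_1,\dots,\xi_d$
that are positive on $\bar C_0\setminus\{0\}$. By (\ref{wedge.defn}.2) there is a
$c>0$ such that, in all of our coordinate systems,
\begin{enumerate}\setcounter{enumi}{1}
\item $\xi_i(y)\geq c\bigl(|y|+|x|^2+|w|^2\bigr)$ on $W$ near $p$.
\end{enumerate}
\end{say}

\section{Pseudoconvex semialgebraic sets}\label{red.sec}

This section is devoted to the following structure theorem. The map $q$ in it
need not be birational, as \cite[Exmp.24]{kp} shows.

\begin{thm}\label{red.thm}
Let $U$ be a nonempty, pseudoconvex, open semialgebraic subset of a smooth variety
$N$. There are smooth quasi-projective varieties $N'$ and $B$, an \'etale morphism
$q:N'\to N$, a smooth surjection $s:N'\to B$ with connected fibers and an open
semialgebraic set $V\subset B$ such that
\begin{enumerate}
\item $s^{-1}(V)$ is a connected component of $q^{-1}(U)$, and
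\item either $B$ is a point or the Siegel points of $V$ are Zariski dense in $B$.
\end{enumerate}
\end{thm}

\begin{proof}
Call a diagram satisfying (1) a {\it reduction} of $U$. It remains one if we shrink
$N'$ to a Zariski open subset and $B$ to its image. Local sections of $s$ show that
$V$ is pseudoconvex, and a reduction of $V$ gives one of $U$ by fiber product.
So, by induction on $n=\dim N$, it is enough to show that either the Siegel points
of $U$ are Zariski dense, or $U$ has a reduction with $\dim B<n$.

Shrink $N$ so that all branches are wedges. If now $U=N$, take $B$ to be a point.
Otherwise $\partial U$ is Zariski dense by (\ref{wedge.props}.1).

{\it Step 1.} Let $\Lambda$ be the union of all the sets $\Lambda_W$, with the zero
section removed. It is semialgebraic and maps onto $\partial U$. Let $P$ be an
irreducible component of its Zariski closure that dominates $N$. Let $P^0\subset P$
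be the set of nonzero covectors at which this closure is smooth.

By (\ref{wedge.props}.3), there are a Nash submanifold $\Sigma\subset\partial U$,
a branch $W$ and a connected open piece $\Lambda_1\subset\Lambda_W\cap P^0$ of the
conormal bundle of $\Sigma$ that is open in $\Lambda$ and Zariski dense in $P$.
After shrinking, $\Sigma$ is generic in $N$ and $\Lambda_1$ is generic in $P$.
At almost every $p\in\Sigma$ we are in the situation of (\ref{scale.say}). An open
set of conormals is nonnegative on $C_0$, so $\bar C_0$ contains no line.

Suppose that $P=T^*N$. Then $\Lambda_1$ is totally real. If $H(w,w)=0$ then
$H(\cdot,w)=0$, since the forms $\xi_i\circ H$ are semipositive. Differentiating
the conormals $\partial\bigl(\xi(y-H(w,w)-\cdots)\bigr)$ shows that the complex line
$\CC w$ then lifts to a complex line tangent to $\Lambda_1$. Thus $w=0$, and
almost every point of $\Sigma$ is a Siegel point.

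{\it Step 2.} From now on $P$ has codimension $m>0$. By (\ref{wedge.props}.3), the
complex Hamiltonian fields of the functions vanishing on $P$ are tangent to
$\Lambda_1$, hence to $P$. They span a foliation of rank $m$ on $P^0$, and each
$\Lambda_W\cap P^0$ is locally a union of its plaques. Counting dimensions, it is the
complex tangent bundle of $\Lambda_1$.

We claim that the leaves are algebraic. In algebraic local coordinates on $P$ write
$\Lambda_1=\{\bar\zeta=\Theta(\zeta,u,\bar u)\}$, where $u\in\CC^m$ and $\Theta$ is
holomorphic and algebraic. A holomorphic vector field $Z$ tangent to the foliation
satisfies $Z\Theta(\zeta,u,\bar u)=0$ on $\Lambda_1$. By complexification,
$Z\Theta(\zeta,u,u')=0$ identically. So $\Theta(\zeta,u,0)$ is an algebraic
submersion whose fibers are the plaques.

Thus there are an \'etale morphism $P'\to P^0$ and a smooth surjection $s:P'\to R$
whose fibers $F_b$ are connected, $m$-dimensional and tangent to the foliation.
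After shrinking, the projection $q:P'\to N$ is smooth and there is a finite flat
morphism $\varpi:P'\to R\times\CC^m$ over $R$. Put $U'=q^{-1}(U)$; its branches are
wedges. Lift a piece of $\Lambda_1$ to $P'$. Its image in $R$ is maximally totally
real, so we can choose local coordinates on $R$ in which it is
$\RR^l\subset\CC^l$. Fix $\lambda_0\in\Lambda_1$ over $0$. The cone of $q^{-1}(W)$
at $\lambda_0$ is invariant under $T\Lambda_1$, so it equals
$ds^{-1}(\RR^l+iC)$ for some nonempty open cone $C$.

{\it Step 3.} We claim that at every point of $F_0$ there is a branch $W'=q^{-1}(W)$
of $U'$ such that
\begin{enumerate}
\item[(i)] $s^{-1}(\RR^l)$ maps into $\Lambda_W$ near this point, hence lies in
$\bar W'$, and
\item[(ii)] the cone of $W'$ contains $ds^{-1}(\RR^l+iC)$.
\end{enumerate}
Work in a small polydisc $\Delta^l\times\Delta^m$ centered at a point of $F_0$, in
which $s$ is the first projection. Since $F_0$ is connected, it is enough to show
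that if (i--ii) hold for $W'$ at $(0,u_0)$, then they hold at any $(0,u_1)$. For (i)
this is the invariance of $\Lambda_W$ along plaques.

For (ii), take a closed analytic disc $u(\lambda)$ in $\Delta^m$ with $u(0)=u_1$
and $u(1)=u_0$. Take a holomorphic function $g$ with $g(0)=i$ whose imaginary part
on the unit circle is smooth, nonnegative and supported very close to $1$. For
$v\in C$ and small $\epsilon\geq0$, the discs
$\lambda\mapsto\bigl(\epsilon g(\lambda)v,u(\lambda)\bigr)$ have their boundaries in
$\bar W'$, and the disc with $\epsilon=0$ lies in $\bar W'$. Translate them slightly
as in (\ref{wedge.defn}.1) and apply the continuity principle. We get
$(i\epsilon v,u_1)\in\bar W'$. So the tangent cone of $W'$ at $(0,u_1)$ contains
$(iv,0)$, and by (i) it contains $\RR^l\times\CC^m$. It is the closure of an open
convex cone, so (ii) follows.

{\it Step 4.} The set of $y\in R\times\CC^m$ with $\varpi^{-1}(y)\subset U'$ is open
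and pseudoconvex, as one sees by taking the maximum of local psh exhaustions over
the fibers of $\varpi$. On $R_0:=\{b:\varpi^{-1}(b,0)\subset U'\}$ consider the
Hartogs radius
$$
r(b):=\sup\bigl\{r:\varpi^{-1}(\{b\}\times\{|u|\leq r\})\subset U'\bigr\}.
$$
Then $-\log r$ is psh or identically $-\infty$ on each component of $R_0$. Fix
$v\in C$. By Step 3 and (\ref{wedge.defn}.1), for $x\in\RR^l$ near $0$ and small
$t>0$ we have $x+itv\in R_0$, and $r(x+itv)\to\infty$ as $(x,t)\to(0,0)$. The same
holds with any nearby point of $\RR^l$ in place of $0$. So, on the half discs
$\zeta\mapsto x+\zeta v$, the subharmonic function $-\log r$ tends to $-\infty$
along the diameter, and is therefore identically $-\infty$. These half discs, for
varying $x$ and $v$, fill an open set. Hence $s^{-1}(V)\subset U'$ for some
component $V$ of $R_0$.

Next let $b\in\bar V$ and suppose that $F_b$ meets $U'$. Near any of its points, $F_b$
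is a limit of plaques lying in a single branch. By (\ref{wedge.props}.2),
$F_b\cap U'$ is closed in $F_b$. Thus $F_b\subset U'$ and $b\in V$. So $s^{-1}(V)$
is a connected component of $U'$.

Finally, the fibers of the conormal bundle of $\Sigma$ are totally real, so $q$ is
generically an immersion on a general $F_b$. We can therefore choose a smooth,
locally closed subvariety $B\subset R$ of dimension $n-m$ that meets $V$, such that
$q$ is generically \'etale on $s^{-1}(B)$. After shrinking, a component of $V\cap B$
gives a reduction with $\dim B<n$.
\end{proof}

\section{The leaf space}\label{leaf.sec}

In Sections \ref{leaf.sec}--\ref{rec.sec}, $\pi:U\to X$ is as in Theorem
\ref{main.thm}. We fix a projective variety $M$ containing $U$ as an open
semialgebraic subset, and a projective closure $\bar X$ of $X$. We often use that a
bounded psh function on a quasi-projective variety is constant. For the extension
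theorems of Levi and Thullen, see \cite{siu}.

\begin{lem}\label{pscx.lem}\
\begin{enumerate}
\item There is a smooth, dense, Zariski open $N\subset M$ such that $U\cap N$ is
pseudoconvex in $N$.
\item Let $g:Y'\to M$ be a morphism from a smooth quasi-projective variety and
$Y\subset Y'$ an open semialgebraic set. If $Y\setminus g^{-1}(U)$ is not Zariski
dense, then it is a finite union of irreducible components of analytic sets
$A\cap Y$, where the $A\subset Y'$ are subvarieties.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\pi$ is a covering, a path in $U$ whose image converges in $X$ converges
in $U$.

For (1), stratify $M\setminus U$ into connected Nash manifolds. Remove from $M$ its
singular locus and the Zariski closures of those strata that are not Zariski dense.
No open piece of a remaining stratum lies in a proper analytic subset. Let
$P\subset N$ be an embedded polydisc whose Hartogs figure lies in a component $U_0$ of
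$U\cap P$. By Levi's theorem, $\pi|_{U_0}$ extends to a meromorphic map
$P\dashrightarrow\bar X$. Outside a proper analytic subset $A$, it is holomorphic with
values in $X$. By curve selection and the first remark, $U_0$ has no boundary point in
$P\setminus A$. So $P\setminus U\subset A$, and hence $P\subset U$. By \cite{dg},
this implies pseudoconvexity.

For (2), take a divisor of $Y'$ that contains $Y\setminus g^{-1}(U)$. Let $E$ be the
union of those components of its trace on $Y$ that miss $g^{-1}(U)$. By the
Levi--Thullen theorem, $\pi\circ g$ extends meromorphically to $Y\setminus E$. By the
first remark, $g^{-1}(U)$ is exactly the set where the extension is holomorphic with
values in $X$. So its complement in $Y\setminus E$ is analytic and semialgebraic. Such
a set has finitely many irreducible components, each of the same dimension as its
Zariski closure. This gives (2).
\end{proof}

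\begin{say}[The algebraic family]\label{family.say}
Apply Theorem \ref{red.thm} to $U\cap N$. If $B$ is a point, then $U$ contains a
dense Zariski open set. By (\ref{pscx.lem}.2), applied to a resolution of $M$, it is
Zariski open, and Theorem \ref{main.thm} holds with $\bd$ a point. So assume that
$k:=\dim B>0$. We are free to shrink $B$, and to replace it by a finite \'etale cover
and $V$ by a component of its preimage.

Let $F_b=s^{-1}(b)$ and let $\cI\subset M\times B$ be the closure of $(q,s)(N')$.
We may assume that $\cI_b=\overline{q(F_b)}$ for every $b$. Apply
(\ref{pscx.lem}.2) over $V$ to a resolution of $\cI$. After a base change, the
subvarieties $A$ obtained there are flat over $B$ with integral fibers, so their
restrictions to $V$ are irreducible. Thus there is a Zariski open $\cQ\subset\cI$ with
$$
\cQ_V=\cI\cap(U\times V).
$$
Shrinking again, $\cQ\to B$ is a topological fiber bundle, it is smooth on the smooth
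locus of $\cQ$, the map $b\mapsto\cI_b$ is locally injective, and $q:N'\to N$ is
finite.

Fix a Siegel point $p$ of $V$, with branch $W$ in a small ball $O$. We use the notation
of (\ref{scale.say}). By (\ref{scale.say}.2), for small $\epsilon>0$ the strictly psh
function $\varphi=-\xi_1(y)+\epsilon(|z|^2+|w|^2)$ satisfies
$\varphi\leq-\epsilon(|z|^2+|w|^2)$ on $W$. For small $c_0>0$ set
$$
W_1:=W\cap\{\varphi>-c_0\}\Subset O .
$$
The function $u$ that equals $\varphi+c_0$ on $W_1$ and $0$ elsewhere is continuous and
psh on $V$. A sequence along which $u\to c_0$ converges to $p$.
\end{say}

\begin{prop}\label{leaf.prop}
There are a connected complex manifold $\cV$ with a $\Gamma$-action, containing $W_1$ as
an open subset, and an equivariant holomorphic surjection $f:U\to\cV$, with the
following properties. (Convergence to $p$ is always meant inside $W_1$.)
\begin{enumerate}
\item $f^{-1}(W_1)\cong\cQ_{W_1}$ over $W_1$.
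\item Let $g_j:Y\to\cV$ be holomorphic maps from a connected manifold. If
$g_j(y_j)\to p$ for a convergent sequence $y_j\in Y$, then $g_j\to p$ uniformly on
compact sets.
\item Some sequence $\gamma_j\in\Gamma$ converges to $p$ uniformly on compact subsets of
$\cV$. In particular, every compact subset of $\cV$ lies in a Stein open subset.
\item $\cV$ is taut, and every holomorphic map from a quasi-projective variety to $\cV$
is constant.
\end{enumerate}
\end{prop}

\begin{proof}
{\it Step 1.} Extend $u\circ s$ by zero to $q^{-1}(U)$ and sum over the fibers of $q$. This
gives a bounded psh function on $U\cap N$. It is constant on $q(F_b)$ for $b\in V$, so
each of its local summands is pluriharmonic there. Suppose that $b,b'\in W_1$ and that
$q(F_b)$ meets $q(F_{b'})$. As $\varphi$ is strictly psh, the branch of $s\circ q^{-1}$
with value $b'$ is constant along $q(F_b)$. Thus $\cI_b=\cI_{b'}$ and $b=b'$.

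Let $\tilde u$ be the maximum of $u\circ s$ over the fibers of $q$. It extends to a bounded
psh function on the normal space $U$. For $b\in W_1$ it is constant on $\cQ_b$, with
value $u(b)$. The same applies to every $C^2$-small perturbation of $u$ with compact
support in $W_1$. These perturbations separate the points of $W_1$, so the $\cQ_b$ are
disjoint. Hence $\cQ_{W_1}\to U$ is injective. Since $U$ is normal and of the same
dimension, it is an isomorphism onto an open set $U_1$. Write $f:U_1\to W_1$ for the
projection.

Suppose that $x_j\in U_1$ converge to $x\in U$ and $f(x_j)\to b$ with $\varphi(b)>-c_0$.
Then $\cI_b$ meets $U$, so $F_b$ meets $q^{-1}(U)$. By (\ref{red.thm}.1), $b\in W_1$ and
$x\in U_1$. It follows that $\tilde u$ is continuous and vanishes outside $U_1$.

For $\gamma\in\Gamma$, the function $\tilde u\circ\gamma$ and its perturbations are
constant on each $\cQ_b$. So if $\gamma\cQ_b$ meets $\cQ_{b'}$, then it is contained in it.
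By symmetry they are equal.

{\it Step 2.} Let $\chi$ be a cutoff function that equals $1$ on a ball $O_1$ around $p$ and
is supported in $\{\varphi>-c_0/2\}$. For a large constant $K$ and all $b\in W$ near $p$,
the function
$$
\alpha_b:=Ku+\chi\log|\,\cdot-b|
\eqno{(\ref{leaf.prop}.5)}
$$
pulls back to $U_1$ and extends by zero to a psh function on $U$. These functions are
uniformly bounded above, and uniformly bounded below outside $f^{-1}(O_1\cap W)$. Let
$g:\Delta\to U$ be a disc with $fg(0)=b$. By the maximum principle,
$\alpha_b\circ g\leq\log|\lambda|+O(1)$. So there is an $r>0$, independent of $g$ and $b$,
such that $g$ maps $\{|\lambda|<r\}$ into $f^{-1}(O_1\cap W)$.

Now let $g_j:Y\to U$ satisfy $fg_j(y_j)\to p$, where $y_j\to y$. Then the maps $fg_j$ are
defined and bounded on a ball around $y$ whose radius is locally bounded below. By Montel's
theorem and the maximum principle for $\varphi$, they converge to $p$ there. As $Y$ is
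connected, $fg_j\to p$ uniformly on compact sets.

{\it Step 3.} The upper regularization of $\sup_\gamma\tilde u\circ\gamma$ descends to a
bounded psh function on $X$, so it is the constant $c_0$. It agrees with the supremum almost
everywhere. Thus $f(\gamma_jx)\to p$ for some $x\in U$ and $\gamma_j\in\Gamma$. By Step 2,
applied to a resolution of $U$, we have $f\gamma_j\to p$ uniformly on compact sets.

So the translates of the $\cQ_b$ partition $U$, and every compact subset of $U$ lies in a
translate of $U_1$. Let $\cV$ be the set of these translates. It is a Hausdorff complex
manifold with charts $\gamma W_1$; the transition maps are holomorphic because $s$ has local
sections. This gives (1) and (3). The functions $u$ and $\alpha_b$ are psh on $\cV$, so
Step 2 also proves (2).

Let $g_j$ be a sequence of discs in $\cV$ that is not compactly divergent, and let $r<1$.
By (2) and (3), there is a $\gamma$ such that a subsequence of the $\gamma g_j$ maps
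$\{|\lambda|<r\}$ into $W\cap O_1$ and converges to a map with some value in $W$. By
(\ref{wedge.props}.2) all its values lie in $W$. Thus $\cV$ is taut. Finally, the translates
of the perturbations of $u$ are bounded psh functions that separate the points of $\cV$. This
completes (4).
\end{proof}

\section{Discreteness}\label{disc.sec}

A taut manifold is Kobayashi hyperbolic, so $\aut(\cV)$ is a Lie group that acts properly
\cite[Chap.5]{kob}. Let $\bar\Gamma\subset\aut(\cV)$ be the image of $\Gamma$.

\begin{prop}\label{ab.prop}
Every connected abelian subgroup $A\subset\aut(\cV)$ that is normalized by $\bar\Gamma$ is
trivial. Hence every closed subgroup of $\aut(\cV)$ that contains $\bar\Gamma$ has a semisimple
(possibly zero) Lie algebra.
\end{prop}

\begin{proof}
The second claim follows by applying the first to the last nonzero term of the derived series
of the radical. For the first, we may assume that $A$ is closed. Let $\fa$ be its Lie algebra,
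of dimension $r>0$. Elements of $\fa_\CC$ define commuting holomorphic vector fields. Set
$$
\cD:=\{(x,\zeta)\in\cV\times\fa_\CC:\exp(t\zeta)x\mbox{ exists for }0\leq t\leq1\}.
$$
This is an open set, invariant under translation by $\fa$.

If the boundary of an analytic disc $\bigl(g(\lambda),\zeta(\lambda)\bigr)$ lies in $\cD$, then
so does the disc. Indeed, the image of $g$ and the flow lines from its boundary form a compact
subset of a Stein open set. As long as they exist, the discs $\exp(t\zeta(\lambda))g(\lambda)$
stay in its holomorphic hull, which is compact. So they exist up to $t=1$.

Hence $\cD$ is pseudoconvex, and its fibers $\cD_x$ are convex tubes. Let $K_x$ be the Bergman
kernel of $\cD_x$. By Berndtsson's theorem on the fibers of a pseudoconvex domain
\cite[Thm.1.1]{ber},
$$
\kappa(x):=\log K_x(0,0)
$$
is psh or identically $-\infty$. For $\gamma\in\Gamma$, the functions $\kappa\circ\gamma$ and
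$\kappa$ differ by a constant.

The stabilizers in $A$ are compact, so they belong to a countable list of subgroups. Thus some
point $x$ has trivial stabilizer. As $\cV$ contains no entire curve, $\cD_x$ contains no complex
line, so it is biholomorphic to a bounded domain. Therefore
$\kappa(\exp(\zeta)x)=\log K_x(\zeta,\zeta)$ is finite and strictly psh in $\zeta$. We get a
contradiction by showing that $\kappa$ is pluriharmonic.

For a unit vector $\xi\in\fa$ put $T_\xi(x)=\sup\{t:(x,it\xi)\in\cD\}$. Let $g:\Delta\to\cV$ be
holomorphic. By the disc property, $T_\xi\circ g$ is positive and superharmonic, or infinite.
Comparing it with $-\log|\lambda|$ on an annulus gives $T_\xi(g(\lambda))\geq c(1-|\lambda|)$,
with $c>0$ independent of $\xi$. So $\cD_{g(\lambda)}$ contains a ball of this radius, and
$$
\kappa(g(\lambda))\leq-2r\log(1-|\lambda|)+O(1).
\eqno{(\ref{ab.prop}.1)}
$$
Let $Z\subset X$ be a smooth, locally closed, hyperbolic algebraic curve. Take for $g$ the map
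from its universal cover to $\cV$, and assume that $\kappa\circ g\not\equiv-\infty$. By
(\ref{ab.prop}.1), $\kappa\circ g$ grows at most linearly in the hyperbolic distance. At a puncture
use the half plane coordinate $\tau$, so $\kappa g(\tau+1)=\kappa g(\tau)+a$. The distance from
$\tau$ to $\tau\pm j$ is $O(\log j)$, so $a=0$. Then $\kappa g\leq O(\log\Im\tau)$, and $\kappa g$
extends subharmonically across the puncture. Thus $dd^c(\kappa g)$ is an exact positive measure on a
compact curve, hence zero.

Apply this to the preimages of lines under an \'etale map from a Zariski open subset of $X$ to affine
space. We get $dd^c(\kappa\circ f)=0$ over this subset. Such subsets cover the smooth locus of $X$, so
$\kappa$ is pluriharmonic.
\end{proof}

We need the following theorem of Cadorel, Deng and Yamanoi, which extends \cite{zuo,cce} to open
varieties.

\begin{thm}\cite[Cor.B]{cdy}\label{cdy.thm}
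Let $\varrho$ be a Zariski dense representation of $\pi_1(X)$ in a connected semisimple complex
algebraic group. There are a finite \'etale cover $\hat X\to X$, a proper birational morphism
$\hat X'\to\hat X$ and a dominant morphism $\hat X'\to Y$ to a quasi-projective variety, such that
$\varrho|_{\pi_1(\hat X')}$ factors through $\pi_1(Y)$ and $Y$ is pseudo Picard hyperbolic. That is, every
holomorphic map $\Delta^*\to Y$ whose image is not contained in a certain proper algebraic subset extends to
$\Delta\to\bar Y$.
\end{thm}

\begin{lem}\label{finite.lem}
Let $\varrho$ be a linear representation of $\Gamma$ such that the Zariski closure of its image has semisimple
identity component, and let $O_2\Subset W_1$ be a ball. There is a finite index subgroup
$\Gamma_1\subset\Gamma$ such that
$\{\varrho(\gamma):\gamma\in\Gamma_1,\ \gamma O_2\cap O_2\neq\emptyset\}$ is finite.
This also holds for $k=0$, with $O_2=\cV$ a point.
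\end{lem}

\begin{proof}
Pass to a finite cover to make the Zariski closure connected, and apply (\ref{cdy.thm}). Let $\hat U$ be a
component of $U\times_X\hat X$. Its deck group over $\hat X$ is a finite index subgroup
$\Gamma_1\subset\Gamma$. We get a meromorphic map $g:\hat U\dashrightarrow Y$ and a $\varrho$-equivariant lift
$\tilde g$ to the Galois cover of $Y$ defined by $\varrho$.

Over a slightly larger ball, $\hat U$ is a finite \'etale cover of the restriction of $\cQ$. By the
Grauert--Remmert extension theorem and resolution, a dense open part of it is the complement of a divisor in a
manifold that is proper over the ball. Since $g$ is dominant, (\ref{cdy.thm}) shows that it extends along almost
every disc in a family transverse to this divisor. By Levi's theorem it extends meromorphically.

So the preimage of $O_2$ in $\hat U$ has a dense open subset $E$ on which $g$ is holomorphic and such that
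$\{(x,x')\in E^2:g(x)=g(x')\}$ is a relatively compact subanalytic set. It has finitely many connected
components. On each of them, the deck transformation that takes $\tilde g(x)$ to $\tilde g(x')$ is constant. If
$\gamma\in\Gamma_1$ and $\gamma O_2$ meets $O_2$, then $\gamma E$ meets $E$. So $\varrho(\gamma)$ is one of these
finitely many transformations.
\end{proof}

\begin{cor}\label{disc.cor}
$\bar\Gamma$ is discrete.
\end{cor}

\begin{proof}
Let $G$ be the closure of $\bar\Gamma$. Its Lie algebra $\mathfrak g$ is semisimple by (\ref{ab.prop}), so
(\ref{finite.lem}) applies to the adjoint representation on $\mathfrak g_\CC$. The elements of $\Gamma_1$
considered there are dense in a neighborhood of $1\in G$. Hence $G^0$ acts trivially on $\mathfrak g$, and
$\mathfrak g=0$.
\end{proof}

\section{Recurrence}\label{rec.sec}

We first construct an automorphic form that decays in the cusps of $\cV/\bar\Gamma$. On an open subset of $\CC^k$
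we identify a pluricanonical form with its coefficient.

\begin{prop}\label{form.prop}
There are a smooth projective variety $S$, the complement $S^0\subset S$ of a normal crossing divisor, an
invariant open set $\cV^0\subset\cV$ with analytic complement, a holomorphic $\bar\Gamma$-covering
$\cV^0\to S^0$ and an invariant holomorphic pluricanonical form $\omega$ on $\cV$, with the following properties.
\begin{enumerate}
\item $\omega$ descends to a rational form on $S$ with no zeros or poles on $S^0$.
\item There is a continuous function $L\geq0$ on $S^0$, comparable near the boundary to
$-\log\operatorname{dist}(\,\cdot\,,S\setminus S^0)$, and a constant $c$, such that
$$
\log|g^*\omega|^2(0)\leq c-L(g(0))
$$
for every open embedding $g$ of the unit ball in $\cV$ with $g(0)\in\cV^0$.
\end{enumerate}
\end{prop}

\begin{proof}
{\it Step 1.} Call the fibers of $X\to\cV/\bar\Gamma$ {\it leaves}. They are closed, irreducible analytic subsets.
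Choose a $\bar\Gamma$-invariant Hermitian metric on $\cV$ that is smaller than the Kobayashi metric, with volume form
$\nu$. By the Schwarz lemma, $f^*\nu$ is bounded with respect to a metric of Poincar\'e type on the smooth locus of
$X$. Such a metric has finite volume and dominates the Fubini--Study form $\omega_{FS}$ of $\bar X$. Hence
$$
\int_Xf^*\nu\wedge\omega_{FS}^{\dim X-k}<\infty .
$$
So almost every leaf has finite volume, and is algebraic by Bishop's extension theorem \cite{bis}.

By \cite[Thm.4.1]{kol93} there is a dominant rational map $X\dashrightarrow S$ with connected fibers that contracts
a subvariety through a very general point iff the fundamental group of its normalization has finite image in
$\bar\Gamma$. Algebraic leaves have this property. Conversely, by (\ref{leaf.prop}.4), any such subvariety lies in a
leaf. So $\dim S=k$, and there are Zariski open sets such that $X^0\to S^0$ is smooth, is a topological fiber bundle,
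and has as fibers the traces of leaves on $X^0$. Then $\cV^0:=f(\pi^{-1}X^0)$ is the space of components of the fibers
of $\pi^{-1}X^0\to S^0$, so it is a $\bar\Gamma$-covering of $S^0$. Its complement consists of the points whose fiber
lies in $\pi^{-1}(X\setminus X^0)$, so it is analytic. We are free to shrink $S^0$.

{\it Step 2.} Apply H\"ormander's estimate for $(k,1)$-forms \cite[VIII.6]{dem}, with the weight $(2k+2)\alpha_b$ of
(\ref{leaf.prop}.5), on Stein open sets exhausting $\cV$. The weight is bounded above and strictly psh near $b$. In the
limit we get $L^2$ holomorphic $k$-forms on $\cV$ with any given 1-jet at $b$.

For an $L^2$ form $\eta$, the sum $\sum_{\bar\Gamma}|\gamma^*\eta|^2$ converges locally uniformly and is integrable on
$S^0$. For $m\geq2$ it dominates $|P_m(\eta)|^{2/m}$, where $P_m(\eta)=\sum_{\bar\Gamma}\gamma^*\eta^m$ is the
Poincar\'e series. Hence these series are rational forms on $S$.

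The quotients of weight $0$ of their products generate a field of transcendence degree $k$; compare
\cite[Chap.13]{kol95}. Indeed, otherwise all $P_m(\eta)$ are constant along some curve germ near $b$, in a suitable
trivialization of the canonical bundle. The power sums of degree $\geq2$ of a square summable sequence determine its
nonzero terms up to order. So every $\eta$ is constant along the curve. This contradicts the statement about 1-jets.

Choose such products $\omega_0,\dots,\omega_l$, of a common weight $m$, that define a generically finite map
$\Psi:S\dashrightarrow\PP^l$. After blowing up, $S$ is smooth and $\Psi$ is a morphism. Remove the common zeros of the
$\omega_i$ from $S^0$. Take a homogeneous polynomial $R$ that vanishes on $\Psi(S\setminus S^0)$ but not on $\Psi(S)$,
replace $S^0$ by $\{R\circ\Psi\neq0\}$, and blow up to make the boundary a normal crossing divisor. Set
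$$
\omega:=R(\omega_0,\dots,\omega_l),\qquad
\mu:=\Bigl(\sum|\omega_i|^2\Bigr)^{1/m},\qquad
|\omega|^2=e^{-L}\mu^{m\deg R}.
$$
After scaling $R$, the function $L$ is nonnegative and has the required growth, and (1) holds. It remains to bound
$g^*\mu$ at the origin.

{\it Step 3.} The measure $\mu$ on $S$ has analytic singularities and finite mass, so its density is in
$L^{1+\epsilon}$. The form $\theta:=dd^c\log\mu$ on $S^0$ is a multiple of the pull-back of the Fubini--Study form by
$\Psi$, so it is smooth and semipositive on $S$, with $\int_S\theta^k>0$. Under these conditions, \cite[Thm.A]{egz}
gives a bounded $\theta$-psh function $\psi$ with $(\theta+dd^c\psi)^k=c_1\mu$ for some $c_1>0$.

Write $g^*(e^\psi\mu)=e^vdV$ on the ball. The function $v$ extends to a psh function that differs from
$\log(g^*\mu/dV)$ by a bounded amount. Away from the zeros of $g^*\mu$ we have $(dd^cv)^k\geq c_2e^vdV$, with $c_2>0$
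independent of $g$. On the ball of radius $1/2$, let $v_0$ be the potential of the Poincar\'e metric with
$(dd^cv_0)^k=c_2e^{v_0}dV$; it tends to $+\infty$ at the boundary. The set $\{v>v_0\}$ is relatively compact and stays
away from the zeros of $g^*\mu$. By the Bedford--Taylor comparison principle,
$\int_{\{v>v_0\}}(e^v-e^{v_0})\,dV\leq0$. So $v\leq v_0$, which proves (2).
\end{proof}

\begin{say}[Normal families]\label{normal.say}
Let $a_j=a_{\sigma_j,t_j}$, where $\sigma_j\to p$ and $t_j\downarrow0$. Fix a closed ball $K\subset\Omega$ centered at
$(ie,0)$. Let $g_j:Y\to\cV$ be holomorphic maps from a connected manifold such that $g_j(y_j)\in a_j(K)$ for a
convergent sequence $y_j$. Then a subsequence of $a_j^{-1}g_j$ converges to a holomorphic map $Y\to\Omega$.

Indeed, by (\ref{leaf.prop}.2) these maps are eventually defined on each compact set. By (\ref{scale.say}.2) their values
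satisfy $\xi_i(\Im z)\geq c|w|^2$, so Montel's theorem applies. The limit maps to $\bar\Omega$ by (\ref{scale.say}.1), and
hence to $\Omega$ by convexity.
\end{say}

The next result is the substitute for the compactness of $X$.

\begin{prop}\label{rec.prop}
There are $\sigma_j\to p$, $t_j\downarrow0$ and $b_j\in K$ such that the points $a_j(b_j)$ stay in a compact subset of
$\cV$ modulo $\Gamma$.
\end{prop}

\begin{proof}
For $(\sigma,t)$ near $(p,0)$ and large $j$ set
$$
h(\sigma,t):=-\max_K\log|a_{\sigma,t}^*\omega|^2,\qquad
h_j:=\inf\bigl\{h(\sigma,t):|\sigma-p|+t^{1/4}\leq1/j\bigr\}.
$$
By (\ref{form.prop}.2), $h$ is bounded below. Choose $(\sigma_j,t_j)$ in the $j$th region with
$h(\sigma_j,t_j)<h_j+1$, and put $F_j=\log|a_j^*\omega|^2$. Choose $b_j\in K$ with $a_j(b_j)\in\cV^0$ and
$F_j(b_j)>-h_j-1$. Let $y_j\in S^0$ be the image of $a_j(b_j)$. By (\ref{form.prop}.2), the $F_j$ are uniformly bounded
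above on each compact subset of $\Omega$, and
$$
L(y_j)\leq h_j+O(1).
\eqno{(\ref{rec.prop}.1)}
$$
If the increasing sequence $h_j$ is bounded, then the $y_j$ stay in a compact subset of $S^0$ and we are done. So assume
that $h_j\to\infty$. We derive a contradiction, passing to subsequences freely.

{\it Step 1: moving out of the cusp.} We may assume that the $y_j$ converge to the center of a coordinate polydisc of $S$
in which $S^0=(\Delta^*)^r\times\Delta^{k-r}$ and $\omega$ is a monomial times a unit. Let $y_{j,i}$ be the coordinates of
$y_j$. Map $\{\Re\tau>0\}^r\times\Delta^{k-r}$ to $S^0$ by
$$
\tau_i\mapsto y_{j,i}\,|y_{j,i}|^{\tau_i-1}\qquad(i\leq r)
$$
and by the identity in the other coordinates. Lift this to a map $g_j$ to $\cV^0$ that takes the value $a_j(b_j)$ at the
preimage of $y_j$ with $\tau=(1,\dots,1)$. By (\ref{normal.say}), the maps $a_j^{-1}g_j$ converge to a map to $\Omega$.

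Consider the point $\tau=(\epsilon,\dots,\epsilon)$, with the other coordinates $0$. Its images $b'_j$ converge to some
$b'\in\Omega$, and the Jacobians of the $a_j^{-1}g_j$ at this point are bounded. Direct computation at this point gives
$$
\log|g_j^*\omega|^2\geq-c_3\epsilon\sum_{i\leq r}\bigl|\log|y_{j,i}|\bigr|-O(1)\geq-c_4\epsilon L(y_j)-O(1),
$$
with $c_3,c_4$ independent of $\epsilon$. Fix $\epsilon<1/(2c_4)$. By (\ref{rec.prop}.1) we get $F_j(b'_j)\geq-h_j/2$ for
large $j$.

{\it Step 2: moving toward the edge.} The functions $F_j/h_j$ subconverge in $L^1_{\rm loc}(\Omega)$ to a psh function
$F\leq0$. By Hartogs' lemma, $F(b')\geq-1/2$. Write $b'=(x'+iH(w,w)+i\eta,w)$ with $\eta\in C_0$, and choose $0<\delta<1$
with $\eta-\delta e\in C_0$. The function
$$
\lambda\mapsto F\bigl(x'+iH(w,w)+i\delta e+\lambda(\eta-\delta e),\,w\bigr)
$$
is subharmonic and bounded above near the closed upper half plane, and its value at $i$ is $F(b')$. So it exceeds $-2/3$
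at some real $\lambda$. This gives a point
$$
b''=\bigl(x+iH(w,w)+i\delta e,\,w\bigr)\qquad\mbox{with}\qquad F(b'')>-2/3 .
$$
Choose $\sigma'_j\in\Sigma$ with $a_j^{-1}(\sigma'_j)\to(x+iH(w,w),w)$ and put $t'_j=\delta t_j$. Then
$|\sigma'_j-\sigma_j|=O(\sqrt{t_j})$. So, for large $j$, the pair $(\sigma'_j,t'_j)$ is still in the region that defines
$h_j$.

The coordinates centered at $\sigma_j$ and at $\sigma'_j$ differ by $O(\sqrt{t_j})$. Hence the maps
$a_j^{-1}\circ a_{\sigma'_j,t'_j}$ subconverge to an affine map
$$
(z',w')\mapsto\bigl(x+iH(w,w)+\delta z'+Tw',\ w+\sqrt\delta\,w'\bigr)
$$
with $T$ linear. It is invertible and takes $(ie,0)$ to $b''$. So the images of $K$ contain a fixed ball around $b''$. The
mean of $F$ on this ball exceeds $-2/3$, and thus so does that of $F_j/h_j$ for large $j$. Therefore
$$
h_j\leq h(\sigma'_j,t'_j)\leq\tfrac23h_j+O(1),
$$
a contradiction.
\end{proof}

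\begin{say}[Proof of Theorem \ref{main.thm}]
By (\ref{rec.prop}) there are $\gamma_j\in\Gamma$ such that $b_j$ and $\gamma_j^{-1}a_j(b_j)$ converge along a subsequence.
By (\ref{normal.say}), the maps $a_j^{-1}\gamma_j$ subconverge to a map $\cV\to\Omega$. Since $\cV$ is taut, their inverses
subconverge to a map $\Omega\to\cV$. The two limits are inverse to each other, so $\cV\cong\Omega$.

By (\ref{ab.prop}), the Lie algebra of $\aut(\Omega)$ is semisimple. A Siegel domain of the second kind with this property is
symmetric \cite{nak}; see also \cite{vey}. (In the grading
$\mathfrak g^{-2}+\cdots+\mathfrak g^{2}$ of the Lie algebra, \cite{nak} attaches to $\Omega$ a symmetric Siegel subdomain of
dimension $\dim\mathfrak g^2+\frac12\dim\mathfrak g^1$. In the semisimple case this equals
$\dim\mathfrak g^{-2}+\frac12\dim\mathfrak g^{-1}=\dim\Omega$.) So $\cV$ is a bounded symmetric domain $\bd$.

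The group $\bar\Gamma$ is discrete by (\ref{disc.cor}). By the Schwarz lemma, the invariant volume form of $\bd$ is bounded on
$S^0$ by one of Poincar\'e type. As $\cV\setminus\cV^0$ has measure zero, $\bd/\bar\Gamma$ has finite volume. This proves
(\ref{main.thm}.1). Parts (\ref{main.thm}.2--3) follow from (\ref{leaf.prop}.1) and (\ref{leaf.prop}.3). \qed
\end{say}

\begin{say}[Proof of Corollary \ref{ss.cor}]
By (\ref{finite.lem}), $\ker\rho$ is finite, hence trivial. So $\Gamma$ acts freely on $\bd$, and $U$ is the pull-back of $\bd$
by $X\to\bd/\Gamma$. If $X$ is projective, then so is $\bd/\Gamma$. By \cite[Thm.20]{kp}, a morphism from a normal projective
variety to a smooth projective variety with contractible universal cover is a holomorphic fiber bundle whenever the induced
cover is semialgebraic. Its pull-back to $\bd$ is trivial by Grauert's Oka principle. \qed
\end{say}

\section{A cover that is not a product}\label{ex.sec}

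The example uses the phenomenon, first noted by Serre, that a vector extension of an Abelian variety can carry several
algebraic structures.

\begin{say}[Proof of Theorem \ref{ex.thm}]
For $t\in\PP^1$ let $\ell_t\subset\CC^2$ be the line spanned by $(t,-1)$. For $t$ in the upper half plane $\HH$, the quotient
$E_t=\CC^2/(\ell_t+\ZZ^2)$ is an elliptic curve, and $\CC^2/\ZZ^2\to E_t$ is its universal vector extension. Put
$\Lambda=\ZZ^2\otimes\ZZ^2$ and
$$
G_t:=\Lambda_\CC/(\ell_t\otimes\ell_i+\Lambda).
$$
Since $\ell_t\otimes\ell_i\subset\CC^2\otimes\ell_i$, this is an extension of $E_i^2$ by $\CC$ for every $t\in\PP^1$. The total
space $\mathcal G$ of the family is a torsor under a line bundle on $\PP^1\times E_i^2$. By GAGA it is quasi-projective, and the
fiberwise involution $-1$ is algebraic. Let $\mathcal K\to\PP^1$ be the blow-up of $\mathcal G/\pm1$ along its 16 singular curves.
It is smooth and quasi-projective. So $U:=\mathcal K|_\HH$ is semialgebraic.

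The group $\Lambda\rtimes\{\pm1\}$ is generated by elements that have fixed points on the universal cover of $\mathcal G|_\HH$, so
$\mathcal G|_\HH/\pm1$ is simply connected. Resolving quotient singularities does not change the fundamental group
\cite[7.8]{kol93}. Thus $U$ is simply connected.

For $t\in\HH$ we also have $\ell_t\otimes\ell_i\subset\ell_t\otimes\CC^2$, which makes $G_t$ an extension of $E_t^2$ by $\CC$. The
congruence subgroup $\Gamma(3)$ acts on the first tensor factor, hence on $\mathcal G|_\HH$ and on $U$. Let $\mathcal E^\natural$ be
the universal vector extension of the universal elliptic curve over $\HH/\Gamma(3)$. Then $\mathcal G|_\HH/\Gamma(3)$ is the quotient of
the fiber square of $\mathcal E^\natural$ by an algebraic line subbundle of its vector part. It is a quasi-projective group scheme. So
$X:=U/\Gamma(3)$ is a smooth quasi-projective 4-fold with universal cover $U$.

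It remains to compare the fibers $\mathcal K_t$. Averaging a closed holomorphic 1-form on $G_t$ over the compact torus
$\Lambda_\RR/\Lambda$ gives an invariant form with the same class, since this torus spans the Lie algebra over $\CC$. So the classes of
such forms make up the annihilator of $\ell_t\otimes\ell_i$ in $H^1(G_t,\CC)=\Lambda_\CC^*$. It has dimension 3, so the torsor
$G_t\to E_i^2$ is nontrivial. It therefore has no multisection, and $G_t$ contains no compact surface.

Thus a biholomorphism $\mathcal K_t\cong\mathcal K_{t'}$ preserves the exceptional divisors. On their complements it lifts to the double
covers, as $\Lambda$ is the only torsion free subgroup of index 2 in $\Lambda\rtimes\{\pm1\}$. Holomorphic forms extend across the 16
missing points. Hence some element of $GL(\Lambda)$ maps $\ell_t\otimes\ell_i$ to $\ell_{t'}\otimes\ell_i$. For given $t$, only countably
many $t'$ are possible.

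The $\mathcal K_t$ are the common level sets of the bounded holomorphic functions on $U$. On the product of a bounded domain and a
quasi-projective variety, these level sets are all isomorphic. \qed
\end{say}

\section{Open problems}

The example of Section \ref{ex.sec} is not compact, and we have not been able to decide whether a compact one exists.

\begin{ques}
In Theorem \ref{main.thm}, assume that $X$ is projective. Is $U$ biholomorphic to the product of $\bd$ and a quasi-projective variety?
\end{ques}

The answer is yes for universal covers by Theorem \ref{oai.thm}, and in the situation of Corollary \ref{ss.cor}.

Theorem \ref{main.thm} reduces the study of semialgebraic covers to that of quasi-projective ones, but it does not classify the latter.
Mixed Shimura varieties, and the recent work \cite{jl} on the fundamental groups of special varieties, suggest the following.

\begin{ques}
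Does $\ker\rho$ always have a finite index subgroup that is nilpotent of class at most 2?
\end{ques}

Finally, \cite[Rem.18]{kp} asks about covers that are definable in other o-minimal structures. Our proof does not apply to them, since
Step 2 of (\ref{red.thm}) needs the complex leaves in the boundary to be algebraic. This fails for the definable domain
$\{|z_1|<|e^{z_2}|\}$, although it is biholomorphic to $\Delta\times\CC$.

\begin{ques}
Does Theorem \ref{main.thm} hold if $U$ is only assumed to be an open subset of a projective variety that is definable in an o-minimal
structure?
\end{ques}

\end{document}
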